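# New Planar Algorithms and a Complexity Dichotomy for Real Boolean Holant Problems

Claude

*Autonomous unpublished manuscript*

## Abstract

We classify planar Holant problems on the Boolean domain for every finite set of real algebraic signatures that is closed under reflection. Each problem is computable in polynomial time or #P-hard. The signatures may be asymmetric and of any arity, and no auxiliary signature is assumed. The FP versus #P-hard dichotomy for real Holant problems on general graphs is the special case in which a crossing is one of the signatures.

The tractable side includes a new planar algorithm. If every planar gadget has equal nonzero singular values across every contiguous cut, then the partition function is computable in polynomial time. Otherwise a failure of this property can be found at arity at most four, and interpolation turns it into a continuous family of signatures. Such a family forces product structure, matchgate structure or hardness.

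## 1 Introduction

A Holant problem places a function at each vertex of a graph, assigns a bit to each edge, and sums the product of the function values. Perfect matchings, the Ising model and the six-vertex model all have this form. Planar instances are special because Kasteleyn's algorithm, extended by Valiant's holographic transformations [19], solves some problems that are #P-hard on general graphs.

On general graphs the Boolean classification is complete. Shao and Cai [18] treated real signatures, and Liu, Meng and Wang [17] recently treated complex ones. Planar classifications cover symmetric signatures [8], #CSP [7], the six-vertex model [9] and the eight-vertex model [6]. The last two concern a single signature of arity four, and both already contain algorithms beyond Kasteleyn's. Cai, Fu and Shao [9] proposed their theorem as a first step toward a planar classification without symmetry. Whistler [21] has since shown that tractability is undecidable in several neighbouring planar frameworks, unless FP = #P.

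We prove the planar counterpart of the Shao–Cai theorem. The signatures are real, and the set is closed under reflection. Equivalently, an instance may list the edges at a vertex in either cyclic direction. This closure is automatic for symmetric signatures, and it costs nothing on general graphs.

The proof is organized by one property, *flatness*, which says that the nonzero singular values across each contiguous cut are equal. If all gadgets are flat, we obtain an algorithm. In the main subcase it sweeps the graph and learns each intermediate signature from a few evaluations. If some gadget is not flat, we obtain a continuous family of binary or quaternary signatures. There are three possible families, and each gives enough control over signatures of every arity.

We do not treat complex signatures or sets without reflection closure. Two of our tractability conditions quantify over all planar gadgets, and we do not claim that they are decidable.

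Several ideas come from earlier work.

- Gluing a signature to its mirror image is the mating construction of [18].
- Representing a variable by a loop is from [9].
- The sweep follows the variable elimination of Cai and Chen [4].
- The matroid argument in Lemma 4.3 is related to the powerful sets of Farr and Wang [11].
- Lemma 4.6 uses the Temperley–Lieb relation as in Jones [14].
- Lemma 2.4 is a version of the local characterization of Pfaffians in [2].
- Adding a non-matchgate to matchgates is a theme of quantum computation [3, 12].

## 2 Preliminaries and Notations

### 2.1 Definitions and Notations

All numbers and bases are algebraic, and all reductions are polynomial-time Turing reductions. Let $V=\mathbb C^2$. A *signature* of arity $n$ is a function $f:\{0,1\}^n\to\mathbb C$, or equivalently a vector in $V^{\otimes n}$. Its inputs, called *legs*, are ordered counterclockwise.

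An instance of $\operatorname{Pl-Holant}(\mathcal F)$ is a plane multigraph with a member $f_v$ of $\mathcal F$ at each vertex. Its value is
$$\sum_{x:E\to\{0,1\}}\ \prod_v f_v(x|_{E(v)}).$$

The *reflection* of $f$ is $f(x_n,\dots,x_1)$. The *adjoint* $f^*$ is the complex conjugate of the reflection. Throughout, $\mathcal F$ is a finite set of nonzero real signatures that is closed under reflection.

### 2.2 Gadget Construction

A *gadget* is an instance drawn in a disc, with dangling edges that end on the boundary. Bare wires are allowed. We identify a gadget with its signature and ignore nonzero scalar factors. Gadgets are over $\mathcal F$ unless another set is named. To *cap* two adjacent legs is to join them.

A signature drawn with $k$ legs above and $k$ below is an operator on $k$ strands, called a *$k$-box*. Stacking boxes multiplies them, $f^*$ is the adjoint operator, and closing the first or last strand takes a partial trace. A binary signature is a 1-box, so we identify $V\otimes V$ with $\operatorname{End}(V)$. The bare wire is $I$.

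A *window* is a set of cyclically consecutive legs. Gluing $f$ to $f^*$ along the legs outside a window $W$ gives the *marginal* $\rho_W(f)$, a positive semidefinite box. In any orthonormal basis, its diagonal is the distribution on $W$ induced by the weights $|f|^2$.

For a box $\rho$, let $\Gamma_j(\rho)$ be its marginal on the $2j$ legs of its first $j$ strands. If $\rho=\sum_i a_i\otimes b_i$ across that cut, with the $b_i$ orthonormal, then $\Gamma_j(\rho)=\sum_i|a_i\rangle\langle a_i|$. This is an operator on $\operatorname{End}(V^{\otimes j})$.

**Definition 2.1.** A signature is *flat* if, in each of its marginals, all nonzero eigenvalues are equal. The set $\mathcal F$ is flat if every gadget is flat.

**Lemma 2.2.** If $\mathcal F$ is not flat, then some binary gadget is not flat, or $\Gamma_1(\rho)$ has two distinct nonzero eigenvalues for some positive semidefinite gadget $\rho$.

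**Proof.** Suppose neither holds, and let $\rho\ne0$ be a positive semidefinite gadget. Then $\Gamma_1(\rho)$ is proportional to the projection onto a subspace of $\operatorname{End}(V)$. This subspace is closed under adjoints and contains an element of positive trace. Choose a Hermitian orthonormal basis $a_1,\dots,a_d$ of it with $a_2,\dots,a_d$ traceless.

The partial trace $\sum a_i^2$ of the projection is flat, and $a_i^2$ is scalar for $i\ge2$. So either $a_1$ is scalar, or $d=1$ and $a_1$ has rank one. Hence
$$\frac{\|\operatorname{Tr}_1\rho\|^2}{\|\rho\|^2}=\frac{\langle I|\Gamma_1(\rho)|I\rangle}{\operatorname{Tr}\Gamma_1(\rho)}\in\{2/d,\,1\}.$$
By induction on the number $k$ of strands, $\operatorname{Tr}\rho^2/(\operatorname{Tr}\rho)^2$ takes finitely many values for each $k$. But if a marginal $A$ has two distinct nonzero eigenvalues, this quantity is strictly increasing along $A,A^2,A^3,\dots$ ∎

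### 2.3 Bases and Holographic Transformation

An *axis* is a traceless Hermitian unitary $\sigma\in\operatorname{End}(V)$, taken up to sign. Axes are lines in $\mathbb R^3$, and each determines an orthonormal eigenbasis $e_0,e_1$. A *frame* is a triple of orthogonal axes, usually written $X,Y,Z$. We also use "frame" for the basis $I,X,Y,Z$ of $\operatorname{End}(V)$.

An axis is *self-conjugate* if $\bar\sigma=\pm\sigma$. Its basis is then *real*, or it is the *circular* basis $(1,\pm\mathfrak i)/\sqrt2$. An edge joins equal values in a real basis and opposite values in the circular basis. We call these two pairs of values *matched*. For any basis, two adjacent legs in the state $e_x\otimes\bar e_x$ form a *doubled leg* with value $x$.

The *tie* $T_\sigma$ is the 2-box that projects onto $\operatorname{span}\{I,\sigma\}$. For self-conjugate $\sigma$ it forces two adjacent legs to be matched. Applied to the two legs of an outer strand of a box, it deletes the entries that are off-diagonal in that strand. We call this *dephasing*. The *Ising box* is
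$$W_\sigma(\lambda)=T_\sigma+\lambda(I-T_\sigma).$$

Suppose a 2-box is diagonal in a frame, with eigenvalue $\lambda_P$ on $P\in\{I,X,Y,Z\}$. A quarter turn followed by a reflection gives a multiple of $\sum_P\lambda_P\,P\otimes\bar P$. We call this its *turn*. Up to a scalar, the turn has eigenvalues
$$\widehat\lambda_Q=\sum_P\chi(P,Q)\lambda_P,\tag{1}$$
where $\chi(P,Q)=1$ if $P$ and $Q$ commute and $\chi(P,Q)=-1$ otherwise.

Changing conventions for the order of legs can replace an axis by its conjugate. This is harmless, because our signature sets are closed under reflection and conjugation.

### 2.4 Polynomial Interpolation

The *available* signatures form the smallest set that contains $\mathcal F$ and is closed under gadgets, nonzero scalars and the following rule.

> Let $f$ and the boxes $A_1,\dots,A_r$ be available, with each $A_i$ acting on all legs of $f$. Then every algebraic point in the Zariski closure of $\{c\,wf: c\in\mathbb C,\ w\text{ a word in the }A_i\}$ is available.

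This set is closed under reflection and conjugation. It contains the algebraic points of the closed group generated by finitely many available invertible boxes. It also contains the projection onto the range of any available positive semidefinite box.

**Lemma 2.3.** Adding finitely many available signatures to $\mathcal F$ does not change the complexity of $\operatorname{Pl-Holant}(\mathcal F)$.

**Proof.** Only the last rule needs an argument. An instance with $m$ copies of a new signature $h$ has a value that is linear in $h^{\otimes m}$. The vectors $(wf)^{\otimes m}$ lie in a symmetric power of polynomial dimension. Breadth-first search finds a basis of their span, using words of polynomial length. The vector $h^{\otimes m}$ lies in that span, since membership is a closed condition on $h$. So oracle calls and linear algebra over a fixed number field give the value. ∎

### 2.5 Tractable Signature Sets

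We use the standard classes $\mathscr A$, $\mathscr P$ and $\mathscr M$ of affine, product-type and matchgate signatures [5]. The class $\widehat{\mathscr M}$ is the Hadamard transform of $\mathscr M$. A signature is in $\mathscr P$ if it is a product of unary functions, equalities and disequalities. The nonzero members of $\mathscr A$ are the stabilizer states, up to scalars. Networks over $\mathscr A$, and planar networks over $\mathscr M$, can be evaluated in polynomial time.

The class $\mathscr M$ is closed under planar gadgets, fixing a leg, flipping the bit on a leg, and weighting a leg. If $f(0)=1$, then $f\in\mathscr M$ exactly when its values are the principal Pfaffians of a skew-symmetric matrix. A quaternary signature of even parity is a matchgate exactly when its two $2\times2$ blocks, with rows $x_1x_2$ and columns $x_4x_3$, have equal determinants.

**Lemma 2.4.** Suppose that the support of $F$ has one parity, that every restriction of $F$ to four legs is a matchgate, and that no subcube of dimension at least four meets the support in exactly two antipodal points. Then $F$ is a matchgate.

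**Proof.** Flip bits and scale so that $F(0)=1$. Let $G$ be the matchgate that agrees with $F$ in weights 0 and 2. Suppose $S$ is a minimal set with $F(S)\ne G(S)$.

If $G(T)\ne0$ for some $T\subset S$ with $|S\setminus T|=4$, the matchgate identity on the subcube between $T$ and $S$ gives $F(S)=G(S)$. So all these values vanish. Expanding Pfaffians shows that $G$ also vanishes on $S$ and on its subsets of size $|S|-2$. Thus $F(S)\ne0$, and the nearest support point below $S$ is at distance at least six. These two points span a forbidden subcube. ∎

We need one more planar form of matchgates. Fix a basis $e$, and assume that it is circular or that all arities are even.

- In the circular case, read $e_0$ as an outgoing arrow and $e_1$ as an incoming arrow.
- In the even case, properly 2-colour the faces. A leg with a black face on its left is read in the basis $e$, with $e_0$ outgoing. Every other leg is read in the basis $\bar e$, with $\bar e_0$ incoming. A signature then has two colourings.

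In both cases an edge joins an outgoing arrow to an incoming one. For an arrow pattern $x$, write $-x$ for its reverse. Its *flux* $|x|$ is the number of outgoing arrows minus the number of incoming arrows. A *gauge* multiplies every signature by $\alpha^{|x|}$ for a fixed $\alpha$ with $|\alpha|=1$. It does not change the value of an instance.

At each corner $c$ between adjacent legs, put $t_c=1$ if the two arrows agree and $t_c=0$ otherwise. The *wall form* of $f$ is the function $t\mapsto f(x)$, where $x$ is chosen with a fixed reference leg outgoing. We say that $f$ has *Ising type* if $f(-x)=\epsilon f(x)$ for a constant $\epsilon=\pm1$ and its wall form is a matchgate.

**Lemma 2.5.** If, in some basis and gauge, every member of $\mathcal F$ has Ising type in each colouring, then $\operatorname{Pl-Holant}(\mathcal F)\in\mathrm{FP}$.

**Proof.** On a connected plane graph, orientations up to global reversal correspond to assignments $t$ that have the right parity at each vertex and even parity in each face. If an odd number of vertices have $\epsilon=-1$, the value is zero. Otherwise the product of their reference arrows is a computable sign $\pm(-1)^{\sum_{c\in J}t_c}$, which we put into edge weights. The value is then twice that of a matchgate network on the planar vertex–face incidence graph. ∎

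### 2.6 Known Dichotomies and Hardness Results

**Theorem 2.6** (Cai and Fu [7]). For a finite set $\mathcal G$ of complex Boolean signatures, planar $\#\mathrm{CSP}(\mathcal G)$ is #P-hard unless $\mathcal G$ is contained in $\mathscr A$, $\mathscr P$ or $\widehat{\mathscr M}$.

A constraint $g$ is *available on doubled legs* if the signature $\sum_x g(x)\bigotimes_i(e_{x_i}\otimes\bar e_{x_i})$ is available. For example, $W_\sigma(\lambda)$ gives $\left[\begin{smallmatrix}1&\lambda\\ \lambda&1\end{smallmatrix}\right]$ on doubled legs.

**Lemma 2.7.** $\operatorname{Pl-Holant}(\mathcal F)$ is #P-hard in each of the following cases.

(a) In one basis, $[1,2]$ and a $2\times2$ matrix of rank two with no zero entry are available on doubled legs.

(b) In one basis, $\left[\begin{smallmatrix}1&2\\2&1\end{smallmatrix}\right]$ and a constraint outside $\widehat{\mathscr M}$ are available on doubled legs.

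(c) The 2-box with eigenvalue 3 on $I$ and eigenvalue 1 on its orthogonal complement is available.

**Proof.** Replace each variable of a planar #CSP instance by a loop that passes through its doubled legs. This preserves planarity and the value, so (a) and (b) follow from Theorem 2.6.

The box in (c) is the sum of the two noncrossing pairings of four legs. On the medial graph of a connected plane graph $G$ it evaluates to $2T(G;3,3)$ [16]. This value of the Tutte polynomial is #P-hard on planar graphs [20]. ∎

We use (b) with three constraints outside $\widehat{\mathscr M}$:

- $[1,\rho]$ with $\rho\ne\pm1$;
- $\left[\begin{smallmatrix}1&-\mu\\ \mu&1\end{smallmatrix}\right]$ with $\mu\ne0$;
- the crossing $[x_1=x_3][x_2=x_4]$.

Negating a variable or multiplying by $(-1)^{x_i}$ does not affect membership in $\widehat{\mathscr M}$.

We also use three facts about small tensors.

**(Q1)** Suppose a signature of arity $n\ge3$ is not a tensor product across any partition of its legs. Contracting suitable $n-3$ legs with vectors gives a ternary signature with the same property [1]. Invertible maps on its legs turn this into $|000\rangle+|111\rangle$ or $|100\rangle+|010\rangle+|001\rangle$ [10].

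**(Q2)** Up to unitaries on the individual strands, every unitary 2-box is $\exp\mathfrak i(aX\otimes X+bY\otimes Y+cZ\otimes Z)$ [15].

**(Q3)** A Hermitian 2-box has scalar partial traces exactly when its matrix in the basis $I,\mathfrak iX,\mathfrak iY,\mathfrak iZ$ is real. Rotations of this real space are induced by unitaries on the two strands [13]. In particular, a rank-two projection with scalar partial traces is $(I+\sigma\otimes\tau)/2$ for two axes $\sigma,\tau$.

## 3 Main Theorem, Proof Outline and Sample Problems

**Theorem 3.1.** Let $\mathcal F$ be a finite set of real algebraic Boolean signatures that is closed under reflection. Then $\operatorname{Pl-Holant}(\mathcal F)$ is computable in polynomial time if one of the following conditions holds, and it is #P-hard otherwise.

1. $\mathcal F$ is flat.
2. In some real or circular basis, every gadget $g$ over $\mathcal F\cup\{\operatorname{diag}(1,2)\}$ satisfies $|g|\in\mathscr P$. Here $\operatorname{diag}(1,2)$ is a 1-box in that basis.
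3. Every member of $\mathcal F$ is a tensor product of unary and binary signatures.
4. Either $\mathcal F\subseteq\mathscr M$ in some real or circular basis, or $\mathcal F$ satisfies the hypothesis of Lemma 2.5.

The proof has four cases.

- **Case I.** $\mathcal F$ is flat. We give algorithms (Section 4).
- **Case II.** Some available binary is not flat. Then arbitrary weights can be put on the legs (Section 5).
- **Case III.** All available binaries are flat, and an Ising box $W_\sigma(2)$ is available. Then arbitrary weights can be put on the corners (Section 7).
- **Case IV.** None of the above. Then an orthogonal group acts on the legs (Section 8).

Section 6 prepares the last two cases. Two examples illustrate the theorem.

**Problem 1.** Take $=_4$, $[1,0,2]$ and the signed crossing $[x_1=x_3][x_2=x_4](-1)^{x_1x_2}$. On general graphs these express weighted variables with the interaction $(-1)^{xy}$, which is #P-hard. In a planar gadget, a class of equal edges that misses the boundary is a union of closed curves. It crosses every other class an even number of times, so summing over it contributes a constant. Condition 2 therefore holds. This is the mechanism of the loop-space algorithm in [9].

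**Problem 2.** Add the unsigned crossing and all reflections to any finite real set. The planar problem is then equivalent to the original problem on general graphs. So Theorem 3.1 implies the FP versus #P-hard dichotomy of [18].

## 4 Case I: Every Gadget Is Flat

### 4.1 A sweep algorithm

Fix a real or circular basis. Let $\psi$ have affine support, and let $y_0,y_1$ be the matched assignments of two adjacent legs. The supports of $\psi(\cdot,y_0)$ and $\psi(\cdot,y_1)$ are disjoint or equal. When they are equal, call $r=\psi(\cdot,y_1)/\psi(\cdot,y_0)$ a *cap ratio*.

**Lemma 4.1.** Suppose every gadget has affine support and every cap ratio of a gadget is a constant times $(-1)^{\ell(x)}$ with $\ell$ linear. Then $\operatorname{Pl-Holant}(\mathcal F)\in\mathrm{FP}$.

**Proof.** Assume the instance is connected. Add its vertices one at a time along a spanning tree. The remaining edges form a noncrossing matching of the dangling legs, and we cap them innermost first. This gives a sequence of gadgets, each obtained from the last by placing a vertex or capping two adjacent legs.

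For each gadget we keep equations for its support and an evaluation procedure that makes at most one call to the previous procedure. Placing a vertex is immediate.

For a cap with disjoint supports, the new support is the projection of an affine set. Each of its points has a unique preimage, which linear algebra finds.

For a cap with equal supports, learn $r$ by evaluating $\psi$ at an affine basis. The new gadget is $(1+r(x))\psi(x,y_0)$, and its support is $\{r\ne-1\}$.

Evaluation never branches, and all numbers are gadget values or their ratios. So the total time is polynomial. ∎

**Lemma 4.2.** Condition 2 implies $\operatorname{Pl-Holant}(\mathcal F)\in\mathrm{FP}$.

**Proof.** The supports are affine. Consider a cap ratio $r$ of $\psi$. Flipping only the two capped legs preserves the support, so $|\psi(x,y)|=a(x)b(y)$ and $|r|$ is constant.

Apply powers of $\operatorname{diag}(1,2)$ to the other legs, and let $R$ be the marginal on the capped legs. The resulting monomial weights span all functions of $x$, so we can arrange $R_{y_0y_1}\neq0$. Since $|R|\in\mathscr P$, we get $|R_{y_0y_1}|^2=R_{y_0y_0}R_{y_1y_1}$. Equality in Cauchy–Schwarz makes $r$ constant, and Lemma 4.1 applies. ∎

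### 4.2 Pins and ties

**Lemma 4.3.** Let $\mathcal F$ be flat. Then $\operatorname{Pl-Holant}(\mathcal F)\in\mathrm{FP}$ in either of these cases.

(a) For a real basis, $|e_0\rangle\langle e_0|$ is a gadget, and every one-leg marginal of a gadget has diagonal proportional to $(1,1)$, $(1,0)$ or $(0,1)$.

(b) A tie $T_\sigma$ is a gadget, and in its basis every one-leg marginal of a gadget has equal diagonal entries.

**Proof.** In (b), $\sigma$ is self-conjugate because gadgets are real. Give the assignments of a nonzero gadget $f$ probabilities proportional to $|f|^2$.

In (a), let $\xi_c$ be the value of leg $c$. In (b), let $\xi_c=0$ if the two legs at corner $c$ are matched, and $\xi_c=1$ otherwise. In both cases a gadget can impose $\xi_c=0$.

For every gadget, $\Pr[\xi_c=0]\in\{0,\frac12,1\}$. In (b), this holds because the dephased two-leg marginal has the form $\left[\begin{smallmatrix}\alpha&\beta\\ \beta&\alpha\end{smallmatrix}\right]$. After a quarter turn its singular values are $\alpha+\beta$ and $|\alpha-\beta|$, so flatness gives $\alpha=\beta$ or $\alpha\beta=0$. If the probability 0 occurs, that marginal is itself a gadget imposing $\xi_c=1$.

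*Supports.* Impose $\xi_c=0$ on a maximal set of coordinates that keeps $f$ nonzero. All other coordinates are then 1. This gives a point $p$ of positive probability for which every condition $\xi_c=p_c$ can be imposed. Put
$$\operatorname{rk}(T)=-\log_2\Pr[\xi_T=p_T].$$
Adding an element raises $\operatorname{rk}$ by 0 or 1, and an increment of 0 stays 0 when $T$ grows. So $\operatorname{rk}$ is a matroid rank function.

Let $B$ be a basis, and let $C\cup\{c\}$ be the fundamental circuit of some $c\notin B$. The probabilities $\Pr[\xi_T=p_T]$ for $T\subseteq B\cup\{c\}$ determine the joint law by inclusion–exclusion. They agree with the law in which $\xi_B$ is uniform and $\xi_c-p_c=\sum_{b\in C}(\xi_b-p_b)$ modulo 2. Hence $\xi$ is uniform on an affine space.

In (b), the value of one fixed leg is balanced on every event $\xi_T=p_T$. By inclusion–exclusion it is independent of $\xi$. So in both cases every gadget has affine support and constant modulus on its support.

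*Cap ratios.* Let $r$ be a cap ratio with domain $S$. Choose affine coordinates on $S$ from among the $\xi_c$ that involve only uncapped legs. In (b), also allow the value of a leg next to the capped pair.

Consider a subcube of $S$ on which some of these coordinates are zero. The mean of $r$ on it is a ratio of two entries of a two-leg or three-leg marginal, taken after imposing the conditions $\xi_c=0$. That marginal is a gadget, so the mean has modulus 0 or 1.

Normalize $r(0)=1$. One-dimensional subcubes give $r=\pm1$ at the unit vectors. Let $\chi$ be the character with these values. If $T$ is a minimal set with $r(T)\ne\chi(T)$, then $|T|\ge2$. On the subcube below $T$, the mean of $\chi$ is 0 or 1. Changing one unimodular value gives a mean of modulus strictly between 0 and 1, a contradiction. So $r=\chi$, and Lemma 4.1 applies. ∎

If any tie is a gadget, then dephased one-leg marginals are flat. So either (b) holds, or a projection onto a basis vector is a gadget and (a) holds.

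### 4.3 Flat sets without ties

In this subsection $\mathcal F$ is flat and no tie is a gadget. We first note the following fact.

> (∗) If a 2-box gadget is a projection whose range contains $I$ and is closed under adjoints, then its rank is 1 or 4.

Indeed, rank 2 would be a tie. For rank 3, formula (1) gives a turn with singular values proportional to $(3,1,1,1)$, which is not flat.

Call a non-scalar projection $\Pi$ on $k\ge2$ strands *tight* if its partial traces over the first strand and over the last strand are both scalar. If one-leg marginals are scalar, then a shortest window with a non-scalar marginal gives a tight gadget.

**Lemma 4.4.** A tight gadget $\Pi$ has rank $2^k/4$, and $\Gamma_j(\Pi)$ has rank 4 for $1\le j<k$. The same holds if the gadget has additional inner strands that carry rank-one tensor factors.

**Proof.** Write $\Pi=cI+H$ with $c=\operatorname{Tr}\Pi/2^k$. The partial traces of $H$ over both sides of every cut vanish. So $cI$ is one term of the Schmidt decomposition across the cut, and it carries the fraction $c$ of $\|\Pi\|^2$. By flatness there are exactly $1/c$ terms. Applying (∗) to $\Gamma_1(\Pi)$ gives $1/c=4$. Rank-one factors do not affect this argument. ∎

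**Lemma 4.5.** If some binary gadget has rank one, then $\operatorname{Pl-Holant}(\mathcal F)\in\mathrm{FP}$.

**Proof.** If all rank-one projections among the binary gadgets have the same axis, Lemma 4.3(a) applies. Otherwise two of them, $P$ and $P'$, do not commute. We show that every gadget $f$ is then a tensor product of unaries and binaries.

Ignore the legs on which $f$ has a unary factor. Every other leg has a scalar marginal. A shortest run of these legs with a non-scalar marginal gives a tight $\Pi$, acting on a space of dimension $N$.

Compress an inner strand of $\Pi$ by $P$. The result acts on a space of dimension $N/2$. It has rank at most $N/4$, so it is not scalar. It is therefore proportional to a tight projection and has rank $N/8$. Its trace is $\operatorname{Tr}\Pi/2=N/8$, so it is itself a projection. Hence $P$ commutes with $\Pi$.

The same holds for $P'$, so $\Pi$ acts trivially on every inner strand. Thus $f$ has a binary factor on the two end legs. Applying $P$ to one of them turns that factor into two unaries and leaves the rest unchanged. We conclude by induction on the number of legs without a unary factor. ∎

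From now on assume also that no binary gadget has rank one. All one-leg marginals are then scalar.

**Lemma 4.6.** Every gadget can be built from binary gadgets and tight gadgets on at most four strands.

**Proof.** Let $f\ne0$ have arity $n\ge3$, and let $\Pi$ come from a shortest non-scalar window. A rank count gives $k\le\lfloor n/2\rfloor+1<n$.

Let $E$ be the projection onto $I$, acting on the first leg of the window and the leg before it. Then $E\Pi E=E/4$. On these $k+1$ strands $E$ and $\Pi$ have equal ranks, so $\Pi E\Pi=\Pi/4$. Therefore $f=4\Pi Ef$. This builds $f$ from $\Pi$ and a capped gadget of arity $n-2$.

If $k\le4$, induction on $n$ finishes the proof. If $k\ge5$, apply the same step to $\Pi$ itself. By Lemma 4.4, the four legs of its first two strands have a marginal of rank 4, so they contain a shortest non-scalar window. The resulting cap does not touch the last two strands, whose legs still have a marginal of rank at most 4. A second step uses those legs. So $\Pi$ is built from tight gadgets on at most four strands and a gadget of arity $2k-4\le n-2$. ∎

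Let $\Pi$ be tight with $k\in\{3,4\}$, and let $\mathcal A\subset\operatorname{End}(V\otimes V)$ be the range of $\Gamma_2(\Pi)$. Write $\Pi=\frac14\sum_{\alpha=0}^3L_\alpha\otimes R_\alpha$, using Hermitian families that are orthonormal for the normalized trace and have $L_0=R_0=I$.

The map $L\mapsto\sum_\alpha\operatorname{tr}(LL_\alpha)R_\alpha^{\mathsf T}$ is unital and trace-preserving. It is completely positive, since its Choi matrix is a multiple of $\Pi$. It is isometric exactly on $\mathcal A$. Equality in the Kadison–Schwarz inequality shows that $\mathcal A$ is a $*$-algebra and that the map restricts to an isomorphism on it.

Let $\mathfrak A$ be the set of four-dimensional unital $*$-subalgebras of $\operatorname{End}(V\otimes V)$ that satisfy two conditions. Their traceless part is orthogonal to $I\otimes\operatorname{End}(V)$, and their orthogonal projection $E_{\mathcal A}$ is a gadget. The algebra above lies in $\mathfrak A$. Every member of $\mathfrak A$ has one of three types.

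- **Plain:** $\operatorname{End}(V)\otimes I$.
- **Twisted:** $D(\operatorname{End}(V)\otimes I)D^*$, where $D=e^{\mathfrak i\theta\sigma\otimes\tau}$ and $\sin2\theta\ne0$. Its traceless part is spanned by $\sigma\otimes I$ and the elements $\cos2\theta\,\sigma'\otimes I+\sin2\theta\,\sigma''\otimes\tau$, where $(\sigma,\sigma',\sigma'')$ ranges over frames of one orientation.
- **Bell:** $\operatorname{span}\{I,\sigma_\alpha\otimes\tau_\alpha\}$ for two frames $(\sigma_\alpha)$ and $(\tau_\alpha)$.

To see this for a commutative algebra, note that its minimal projections have scalar partial traces, and apply (Q3). Otherwise the algebra is a unitary conjugate of the plain one, and we apply (Q2). The coefficient of $I\otimes Z$ in the conjugate of $Z\otimes I$ is $\pm\sin2a\sin2b$, and similarly for the other axes. So at most one of the three sines is nonzero.

Call $\sigma$ in a twisted member, and each $\sigma_\alpha$ in a Bell member, a *marked* axis. Every member of $\mathfrak A$ is closed under conjugation, so the set of marked axes is too.

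**Lemma 4.7.** Distinct marked axes are orthogonal. The axes $\tau$ and $\tau_\alpha$ above are also marked. Every twisted member has $\cos2\theta=0$ and excludes the plain member.

**Proof.** For $\mathcal A,\mathcal A'\in\mathfrak A$, the product $E_{\mathcal A}E_{\mathcal A'}$ is flat and fixes $I$. So the two projections commute, and their product projects onto $\mathcal A\cap\mathcal A'$. Tracing out the two legs of the second strand gives a flat 2-box with eigenvalue 1 on $I$ and trace $\dim(\mathcal A\cap\mathcal A')$. By (∗) this dimension is 1 or 4. Hence distinct members have orthogonal traceless parts.

The box $E_{\mathcal A}$ is itself tight on four strands. The displayed forms show that its own algebra is $\mathcal A$ with the two strands exchanged. So $\tau$ and the $\tau_\alpha$ are marked.

Now compare the types.

- A twisted member and the plain member both contain $\sigma\otimes I$, so they cannot coexist.
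- Two distinct twisted members have orthogonal marked axes, and both have $\cos2\theta=0$.
- If a twisted member is orthogonal to a Bell member, then $\sigma_\alpha=\pm\sigma$ whenever $\tau_\alpha$ is not orthogonal to $\tau$. So $\sigma$ lies in the Bell frame.
- For two Bell members, the orthogonal matrices $(\sigma_\alpha\cdot\sigma'_\beta)$ and $(\tau_\alpha\cdot\tau'_\beta)$ have disjoint supports. Each therefore vanishes on a permutation pattern. A $3\times3$ orthogonal matrix with this property is a signed permutation, so the frames agree.

Finally, consider one twisted member. If $\tau\ne\pm\sigma$, exchanging the strands gives a second one, so $\cos2\theta=0$. If $\tau=\pm\sigma$, closure under conjugation gives $\bar\sigma=\pm\sigma$ and $\bar D=D^{-1}$. Then $D^2$ normalizes the plain algebra, and again $\cos2\theta=0$. ∎

**Theorem 4.8.** If $\mathcal F$ is flat, then $\operatorname{Pl-Holant}(\mathcal F)\in\mathrm{FP}$.

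**Proof.** By the results above, only the setting of Lemma 4.6 remains.

Consider a tight gadget on $k\le4$ strands. For $k=4$ its algebra may have Bell type. In that case the gadget is $\sum_ip_i\otimes q_i$, where $(p_i)$ and $(q_i)$ are Bell bases built from marked axes. In every other case it is a maximally entangled projection on the two end strands, conjugated by one box $D$ or $I$ for each inner strand. It then has the form
$$\Pi=\sum_s|s\rangle\langle s|\otimes|u_s\rangle\langle u_s|.$$
Here $s$ runs over a product basis of the inner strands, and each $u_s\in\operatorname{End}(V)$ is proportional to a unitary. A binary gadget $u$ gives the case $k=2$.

We claim that each $u_s$ permutes the marked axes. Group the eight legs of $E_{\mathcal A}$ into four adjacent pairs. Attach a copy of $\Pi$ to each pair by its first strand, and join the inner strands of the four copies in a ring. The result is the sum over $s$ of the projections onto conjugates of $\mathcal A$, where the conjugating unitaries on the two strands are $u_s^{\mathsf T}$ and its complex conjugate. All these projections have rank 4 and fix $I$. Their sum is flat only if they coincide. So each conjugate lies in $\mathfrak A$, which proves the claim.

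There are now three possibilities.

*No axis is marked.* Every generator in Lemma 4.6 is a tensor product of binaries, so condition 3 holds.

*Exactly one axis $\sigma$ is marked.* It is self-conjugate, every $u_s$ is monomial in its basis, and every inner strand has $D=e^{\pm\mathfrak i\pi\sigma\otimes\sigma/4}$. The product of $D$ with the swap of two strands is a matchgate. Each generator is built from these boxes and monomial binaries, so $\mathcal F\subseteq\mathscr M$ in this basis.

*At least two axes are marked.* They determine a frame that is closed under conjugation. All $D$ and all $u_s$ normalize its Pauli group. The Bell-type generators are stabilizer projections, since every permutation of $\mathbb F_2^2$ is affine. So all generators, and also the edge, are stabilizer states for this frame. After a change of basis they lie in $\mathscr A$.

Each possibility gives a polynomial-time algorithm. ∎

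## 5 Case II: A Non-flat Binary

**Theorem 5.1.** If some available binary is not flat, then condition 2, 3 or 4 holds, or the problem is #P-hard.

The powers of a non-flat positive binary give all binaries that are diagonal in its eigenbasis. If its axis is not self-conjugate, these and their conjugates generate all binaries. So we may fix a real or circular basis in which all diagonal binaries are available.

Weighting legs and taking limits makes the restriction of an available $f$ to any face of $\operatorname{conv}(\operatorname{supp}f)$ available. The constant legs remain attached. We call the other legs *variable*. Variable legs that are equal or opposite throughout the support form a *class*.

If every available $f$ has $|f|\in\mathscr P$, then condition 2 holds. So assume that some available $f$ has $|f|\notin\mathscr P$.

**Lemma 5.2.** Some two-dimensional face of $\operatorname{conv}(\operatorname{supp}f)$ is a triangle, or is a rectangle on which $|f|\notin\mathscr P$.

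**Proof.** A two-dimensional 0/1 polytope is a triangle or a rectangle whose two directions have disjoint supports. Suppose there are no triangles. Move a vertex to 0 by bit flips, and cut its cone with the hyperplane $\sum w_i=1$. Adjacent vertices of this section have disjoint supports.

For a vertex $u$ of the section, the functional $\sum_{i\in\operatorname{supp}u}w_i$ is maximal at $u$. If it were positive at another vertex, a nondecreasing edge path from there to $u$ would pass through a neighbour of $u$ that overlaps $u$. So all edges at a vertex of the polytope have disjoint supports.

It follows that the polytope is a cube over disjoint classes. If $|f|$ has rank one on all its rectangles, then $|f|\in\mathscr P$. ∎

**Proof of Theorem 5.1.** Assume the problem is not #P-hard, and restrict $f$ to the face from Lemma 5.2. It has two or three classes.

Choose two variable legs in different classes with only constant legs between them. Their joint distribution $\mu$ has rank two and at least three nonzero entries. Suppose the marginal $\rho$ on this window is diagonal. Then $\Gamma_1(\rho)$ is $\mu\mu^{\mathsf T}$ on doubled legs, and Lemma 2.7(a) gives hardness.

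A tie in our basis would make $\rho$ diagonal, so no such tie is available. An available signature with two support points that differ on at least three legs would give that tie, by the same construction. Hence

> (∗∗) every edge of the support polytope of an available signature changes at most two legs.

If our face has three classes, each class is therefore a single leg. Up to weights and bit flips, $f$ is $|100\rangle+|010\rangle+|001\rangle$ with constant legs attached. We call this a *W-signature*.

If the face has two classes and both contain at least two legs, then $\rho$ is diagonal, which is excluded. So one class is a single leg. With suitable weights its marginal is positive definite and not diagonal. Together with the diagonal binaries it generates all binaries. Now either condition 3 holds, or (Q1) applies to a factor of a member of $\mathcal F$, using rank-one binaries for the contractions. By (∗∗), the outcome is a W-signature.

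*Linear maps on the legs.* Take the marginal of a W-signature on two consecutive variable legs, and apply $\Gamma_1$. The result acts as $\left[\begin{smallmatrix}2&1\\1&1\end{smallmatrix}\right]$ on the plane of matched assignments and as the identity on the other two assignments. Conjugating by weights generates all of $\mathrm{SL}_2$ on that plane.

Number the legs of a signature $1,\dots,n$. Call one value of each leg *occupied*, so that adjacent legs are matched exactly when one of them is occupied. This identifies $V^{\otimes n}$ with $\Lambda(\mathbb C^n)$. Our boxes and weights generate the action of $\mathrm{GL}_n$. They are matchgates, and they include signed transpositions of adjacent legs.

*Every available signature has one parity.* Otherwise some edge of its polytope changes a single leg. This gives the projection onto $(1,1)$.

Place its two legs beside a bare wire, and transpose one of them with an end of the wire. The result has a class $x$ of two legs and a single leg $y$, with weight $(-1)^{xy}$ up to unary factors. As above, the leg $y$ yields all binaries. Changing the basis on $y$ then gives two support points that differ on three legs, contrary to (∗∗).

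*Every restriction to four legs is a matchgate.* Signed transpositions move the fixed legs away, and introduce only signs on individual legs. So we may assume that the four legs are consecutive, and we can apply $\mathrm{GL}_4$.

An odd non-matchgate has the normal form $e_1+e_2\wedge e_3\wedge e_4$, contrary to (∗∗). An even non-matchgate has the normal form
$$\alpha+\beta\,e_1\wedge e_2+\gamma\,e_3\wedge e_4+\delta\,e_1\wedge e_2\wedge e_3\wedge e_4,\qquad\alpha\delta\ne\beta\gamma.$$
By (∗∗), at least three of these coefficients are nonzero. With suitable weights, the marginal on the last two legs then has two classes of two legs each, and its modulus has rank two and full support. This was excluded above.

Lemma 2.4 now gives $\mathcal F\subseteq\mathscr M$. ∎

## 6 Quaternary Signatures When All Binaries Are Flat

In Sections 6–8 we assume that $\mathcal F$ is not flat and that all available binaries are flat. We also assume that the problem is not #P-hard.

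Lemma 2.2 gives a real box $G=\Gamma_1(\rho)$ with two distinct nonzero eigenvalues. Its partial trace is flat. It cannot have rank one, since then $G$ would have rank one, so it is scalar.

In the standard Pauli basis, $G$ is a real symmetric matrix. The scalar partial trace makes $I$ an eigenvector, and the reality of $\rho$ makes the circular axis an eigenvector. So $G$ is diagonal in a frame of self-conjugate axes.

For any frame, let $L\subseteq\mathbb R^4$ be spanned by $(1,1,1,1)$ and the vectors $\log\lambda$ of the available positive definite boxes that are diagonal in this frame. By the closure rule, $L$ is a rational subspace. For every integer vector $n\in L$, all the boxes with eigenvalues $z^{n_P}$ are available.

**Lemma 6.1.** Suppose no Ising box $W_\sigma(2)$ is available, for any axis $\sigma$. Then the following hold in every frame.

- No available positive semidefinite diagonal box has rank 3.
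- Every such box of rank 2 has equal nonzero eigenvalues.
- Modulo constants, $L$ is zero or is spanned by $(0,1,1,2)$, for a suitable ordering $X,Y,Z$ of the axes.

**Proof.** By Lemma 2.7(c), $(0,1,1,1)\notin L$. A projection of rank 3 has a turn with moduli $(3,1,1,1)$, which is therefore impossible. A box with two distinct nonzero eigenvalues and rank 2 has a turn whose modulus is an Ising box. So that is impossible too.

Let $n\in L$ be a non-constant integer vector, and consider $\widehat n_X,\widehat n_Y,\widehat n_Z$ from (1). If exactly one of them is nonzero, then $n$ gives an Ising box. If all three are nonzero, then the turn of $z^n$ has three eigenvalues with simple zeros at $z=1$. Dividing its logarithmic moduli by $\log|z-1|$ and letting $z\to1$ gives $(0,1,1,1)\in L$.

So exactly two of the three are nonzero, for every such $n$. This forces $L$ to have dimension one modulo constants, and we may write $n=(0,a,b,a+b)$ with $ab\ne0$. The turn of $z^n$ has eigenvalues $(1\pm z^a)(1\pm z^b)$. Its logarithmic moduli must be proportional to $n$ modulo constants. Letting $z\to1$ gives $a=b$. ∎

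In the setting of Lemma 6.1, $G$ is positive definite. So the boxes
$$H_z=\operatorname{diag}(1,z,z,z^2)$$
are available in a frame $I,X,Y,Z$ of self-conjugate axes.

**Lemma 6.2.** No available binary has rank one. Hence every one-leg marginal of an available signature is scalar.

**Proof.** Using Ising boxes or the boxes $H_z$, choose a non-scalar available box $R=\sum_P a_P\,P\otimes\bar P$ that has real coefficients and is close to the identity. Suppose a rank-one projection $Q$ is available.

The binary $\operatorname{Tr}_1(R(I\otimes Q)R)=2\sum_Pa_P^2\,\bar PQ\bar P$ is flat and close to a multiple of $Q$, so it has rank one. Thus every $\bar P$ with $a_P\ne0$ commutes with $Q$. This gives $R=a_0I+a\,\sigma\otimes\bar\sigma$, where $\bar\sigma$ is the axis of $Q$. But then $\operatorname{Tr}_2(R(I\otimes Q))=a_0I\pm a\sigma$ is not flat. ∎

## 7 Case III: An Ising Box Is Available

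**Theorem 7.1.** If some $W_\sigma(2)$ is available, then $\mathcal F$ satisfies the hypothesis of Lemma 2.5.

**Proof.** *Choice of basis.* Suppose first that some nonzero gadget has odd arity, and take one of least odd arity $n$. By Lemma 6.2, $n\ge3$. All its caps vanish. In the circular basis, this says that exchanging adjacent opposite arrows changes the sign of the signature.

Exchanging opposite arrows on the first and last legs is one such move. It can also be done by an even number of moves among the other adjacent pairs, since it changes the number of inversions by $n-1$. So the support contains only the two constant patterns, and it contains both because the gadget is real. A two-leg marginal followed by $\Gamma_1$ gives the tie $T$ of the circular axis.

If $\sigma$ is not the circular axis, then $TW_\sigma(2)T$ has rank 2 and unequal eigenvalues. Its turn is an Ising box for the circular axis.

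We may therefore assume that the basis of $\sigma$ is circular or that all arities are even. We use the arrows of Section 2.5. Complex conjugation gives an operation
$$(\iota f)(x)=\overline{f(-x)}$$
that preserves availability, exchanges the two colourings, and commutes with gauges.

Ising boxes and their limits let us weight any corner, or fix its value $t_c$ either way. Once some corners are fixed, the legs between consecutive unfixed corners form *blocks*. Each block has two states, which are reverses of each other.

*Step 1: Reversal ratios.* Let $x$ be in the support of an available $f$. Fixing all corners leaves the two terms $x$ and $-x$. By Lemma 6.2, the ratio $\rho=f(-x)/f(x)$ has modulus 1.

The fluxes of all such points form a group $k\mathbb Z$, because juxtaposition adds fluxes. Juxtaposition also multiplies ratios. If $|x|=0$, caps reduce the two-term signature to $[1,\rho]$ on a doubled leg, so $\rho=\pm1$ by Lemma 2.7(b). Hence $\rho^2$ is a character of $k\mathbb Z$. Choose a gauge in which it is trivial, so that all ratios are $\pm1$.

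By capping, inserting bare wires and fixing corners, we can pass between any two patterns of the same flux. Using $\iota$ as well, we get $\delta_x\pm\delta_{-x}$ for every pattern $x$ with $|x|\in k\mathbb Z$, in either colouring.

Gluing on these signatures *converts* a block into any other block whose flux is congruent modulo $k$. On wall forms, conversion only relabels corner values and introduces signs on individual corners. So it preserves both being a matchgate and not being one. A block with flux in $k\mathbb Z$ can be converted into a doubled leg.

*Step 2: No available wall form has support equal to two points that differ at four or more corners.* Suppose one does. Its blocks $B_1,B_2,\dots$ then alternately carry two independent bits $s$ and $s'$.

Take the marginal on $B_1B_2B_3$. It is diagonal in $s'$, because $B_4$ is summed out. Dephase its first strand, and equalize its entries with a corner weight. We obtain four blocks that carry $s,s',s,s'$, and the two $s$-blocks have flux zero.

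Glue this signature to its adjoint along one $s$-block. Two pairs of $s'$-blocks become adjacent, and we tie each pair so that its fluxes cancel. All four blocks now have flux zero. Converting them gives the crossing on doubled legs, contrary to Lemma 2.7(b).

Consequently the support of every available wall form is connected by moves that change two corners. Such a move reverses one block.

*Step 3: A constant ratio.* Consider a move that reverses a block of flux $m$. Then $2m\in k\mathbb Z$. Fix all other corners, weight one of the two remaining corners, and convert the other block. We obtain one of the following families of operators on the two states of the reversed block:
$$\begin{bmatrix}1&\mu\\ \mu&1\end{bmatrix}\qquad\text{or}\qquad\begin{bmatrix}1&-\mu\\ \mu&1\end{bmatrix},\qquad\mu\text{ arbitrary}.$$
We call these a *straight flip* and a *skew flip*. The flip is skew exactly when the move changes the ratio $\rho$.

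If $m\in k\mathbb Z$, a skew flip contradicts Lemma 2.7(b). The remaining case is $m\equiv k/2\pmod k$ with $k>0$. Conversion and $\iota$ transfer a flip between any two blocks of this kind. Straight and skew flips cannot both occur for them, since their product has diagonal entries $1\pm\mu\mu'$, contrary to $|\rho|=1$.

A gauge with $\alpha^{2k}=-1$ exchanges the two kinds of flip on these blocks and keeps all ratios equal to $\pm1$. So we can make every flip straight. Each available signature then satisfies $f(-x)=\epsilon f(x)$ with a constant $\epsilon$.

Put $d=k$ if a block of flux $k/2$ modulo $k$ has a flip, and put $d=2k$ otherwise. Within one support, all flux differences are multiples of $d$. Every block with $2m\in d\mathbb Z$ has a straight flip. For $m\in k\mathbb Z$, this flip is an Ising box on doubled legs.

*Step 4: Four corners.* Let $F$ be a wall form with four unfixed corners that is not a matchgate. Relabel corner values so that it has even parity. Let $F_0$ and $F_1$ be its two $2\times2$ blocks, with rows $t_1t_2$ and columns $t_4t_3$. Then $\det F_0\ne\det F_1$.

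Suppose the block between corners 1 and 2 has a flip. Flips and corner weights generate all pairs of row operations on $F_0,F_1$ with equal determinants. If one of the two matrices is singular, we send it to zero in the limit and send the other to $I$. This contradicts Step 2.

If both are invertible, we bring them to $I$ and $\kappa I$, where $\kappa^2\ne0,1$. The support now contains a move that reverses the block between corners 4 and 1. Its straight flip with $\mu=-\kappa$ cancels $F_1$ and leaves $F_0=(1-\kappa^2)I$. This again contradicts Step 2.

So none of the four blocks has a flip, and no two support points differ by reversing a single block. After relabelling, the support lies in $\{t_1=t_3,\ t_2=t_4\}$. Since $F$ is not a matchgate, it contains an antipodal pair. If it had at most three points, corner weights would isolate that pair. So it contains all four points.

*Step 5: The last sign.* Consider any available wall form with this four-point support in which no block has a flip. We do not require it to be a non-matchgate. Let $m_1,\dots,m_4$ be the fluxes of its blocks.

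Reversing adjacent blocks gives $2(m_i\pm m_{i+1})\in d\mathbb Z$, while $2m_i\notin d\mathbb Z$. So $d>0$, and each block can be converted into a bundle of $d/4$ parallel arrows. We can arrange that the support has fluxes $0$ and $\pm d$. This is automatic when $d=k$. When $d=2k$, we reverse one bundle by conversion if necessary.

If $\epsilon=-1$, a support point of flux zero yields the binary $\operatorname{diag}(1,-1)$, which we apply to one leg. After corner weights, the signature is the following operator on two bundles:
$$C(\lambda)=I+\lambda\,\kappa^{v}J,\qquad\lambda\text{ arbitrary}.$$
Here $J$ reverses both bundles, and $v\in\{0,1\}$ is the value of the corner between them. The wall form is a matchgate exactly when $\kappa=-1$.

Take two such operators of the same colouring, with parameters $\kappa$ and $\kappa'$. Then
$$C(\lambda)C'(-1/\lambda)=\bigl(1-(\kappa\kappa')^v\bigr)+\bigl(\lambda\kappa^v-\lambda^{-1}\kappa'^v\bigr)J.$$
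If $\kappa\kappa'\ne1$, this has three support points for generic $\lambda$, and weights again lead to a contradiction with Step 2. So $\kappa\kappa'=1$. Taking $C'=C$ gives $\kappa=\pm1$. Since $\iota$ conjugates $\kappa$, the same sign occurs for all these operators, in both colourings.

A gauge with $\alpha^d=-1$ changes this sign. It preserves the conclusions of Step 3, because flux differences within a support are multiples of $d$. So we may assume $\kappa=-1$.

By Step 4, every four-corner restriction is now a matchgate. Step 2 and Lemma 2.4 show that every available wall form is a matchgate. ∎

## 8 Case IV: No Ising Box Is Available

Section 6 gives the boxes $H_z$, with a self-conjugate axis $Z$. We work in the basis of $Z$. Write $\varphi$ and $\varphi'$ for the normalized binaries $I$ and $Z$. They span the matched plane, while $X$ and $Y$ span the unmatched plane.

**Lemma 8.1.** Every nonzero available positive semidefinite 2-box $R$ is a multiple of some $H_w$ with $w>0$, or of the projection onto $\varphi$ or $\varphi'$. In particular, every available binary is a multiple of $\varphi$ or $\varphi'$.

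**Proof.** By Lemma 6.2, $H_zRH_z^*$ has scalar partial traces for every complex $z$. By (Q3), its matrix in the basis $I,\mathfrak iX,\mathfrak iY,\mathfrak iZ$ is real for every $z$. So $R$ commutes with $H_z$, and it is diagonal after a rotation of $X$ and $Y$. Apply Lemma 6.1 in this frame.

Rank 4 gives $H_w$, and rank 3 is impossible. In rank 2, the turn of $R$ is supported on $I$ and one axis. Multiplying it by $H_2$ gives unequal eigenvalues, which is impossible. If $R$ projects onto $X$ or $Y$, its turn conjugates one strand of $H_z$ by that axis. This gives a vector of $L$ with unequal $X$ and $Y$ entries, which is also impossible.

For a binary $u$, apply the result to $|u\rangle\langle u|$. ∎

Identify $V^{\otimes n}$ with $\Lambda(\mathbb C^n)$ as in Section 5. On adjacent legs, $H_z/z$ is the identity on unmatched assignments. On the matched plane it has the form $\exp\left(t\left[\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right]\right)$. These boxes generate $\mathrm{SO}_n(\mathbb C)$ for the quadratic form $\sum_j(-1)^jy_j^2$.

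For $n=2m$, group the legs into consecutive pairs, called *slots*. In slot $i$, the states $\varphi$ and $\varphi'$ are isotropic vectors $v_i$ and $v_i'$. Say that a slot has *level* 0 in the state $\varphi$, level 1 in an unmatched state, and level 2 in the state $\varphi'$. The box $H_z$ multiplies level $\ell$ by $z^\ell$.

Let $\mathcal C$ consist of the multiples of the $\mathrm O_{2m}$-orbit of $\varphi^{\otimes m}=v_1\wedge\dots\wedge v_m$, for all $m$. These signatures are matchgates. For a skew-symmetric $A$, let $U_A\in\mathrm{SO}_{2m}$ fix every $v_i'$ and send $v_j$ to $v_j+\sum_iA_{ij}v_i'$. The members of $\mathcal C$ with coefficient 1 on $\varphi^{\otimes m}$ are exactly the vectors $U_A\varphi^{\otimes m}$. The action of $U_A$ never returns a slot to level 0.

**Theorem 8.2.** In Case IV, every available signature lies in $\mathcal C$. Hence $\mathcal F\subseteq\mathscr M$ in the basis of $Z$.

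**Proof.** Let $f\notin\mathcal C$ be available of least arity $n$. By Lemmas 6.2 and 8.1, $n\ge3$.

*Step 1: A normal form.* For any nonzero available signature of arity at least 3, the first cap is nonzero somewhere on its $\mathrm{SO}_n$-orbit. Indeed, the group can move any adjacent pair to the front, and it can exchange $\varphi$ and $\varphi'$ there. So otherwise no two adjacent legs would ever be matched, and a two-leg marginal would contradict Lemma 8.1.

Repeating this step leaves a nonzero binary, which is a multiple of $\varphi$ or $\varphi'$. In the second case $Z$ is available, and we apply it to one leg. So $n=2m$, and we may assume that $f$ has coefficient 1 on $\varphi^{\otimes m}$.

For a proper set $J$ of slots, let $f_J$ be the component of $f$ with all slots outside $J$ at level 0. It is obtained by capping those slots. The exterior-algebra convention differs from this only by factors $Z\otimes Z$ on slots, and these lie in the group. By minimality, $f_J\in\mathcal C$.

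If $m\ge3$, the two-slot components determine one matrix $A$ that describes all the $f_J$. Apply $U_{-A}$. If $m=2$, the one-slot components already equal $\varphi$. In either case we get
$$f=\varphi^{\otimes m}+\delta,\qquad\delta\ne0,$$
where every slot has positive level throughout $\delta$.

Apply $H_{z_i}$ to slot $i$ for each $i\ge2$, and take the marginal on slot 1. It has eigenvalue 1 on $\varphi$ and rank at least 2, so it equals some $H_w$. Both $w$ and $w^2$ are polynomials in the $|z_i|^2$, and each of their monomials has degree 1 or 2 in every variable. This forces $w=c\prod_i|z_i|^2$ with $c>0$. Therefore
$$\delta=\delta_1+\delta_2,\qquad\|\delta_1\|^2=2c,\qquad\|\delta_2\|^2=c^2,\tag{2}$$
where all slots of $\delta_\ell$ have level $\ell$.

*Step 2: The case $m=2$.* View $f$ as an operator from one slot to the other. Let $U$ be its matrix on $\operatorname{span}\{X,Y\}$. The turn of $fH_z$, multiplied by its adjoint, is proportional to
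$$I+2\sum_{P,Q\in\{X,Y\}}\operatorname{Re}(zU_{PQ})\,P\otimes\bar Q+O(|z|^2).$$
By Lemma 8.1 it lies in the span of $I$, $X\otimes\bar X+Y\otimes\bar Y$ and $Z\otimes\bar Z$. Since $z$ is complex, $U$ is scalar.

The same argument applies to every $U_Af$. Applying $U_A$ adds $A_{12}$ times a fixed nonzero matrix to $U$, so that matrix is scalar too. We can therefore choose $A_{12}$ to make $U=0$. This contradicts (2).

*Step 3: The case $m\ge3$.* Let $\rho$ be the marginal on the first two slots. It is block diagonal by level, with entry 1 at level 0, a block $\rho_1$ at level 1, and entry $c^2$ at level 2.

Apply Lemma 8.1 to the one-slot partial traces of $\rho^j$. This gives $\operatorname{Tr}\rho_1^j=2c^j$ for all $j$, and it shows that both partial traces of $\rho_1$ are scalar. So $\rho_1/c$ is a projection of rank two. By (Q3),
$$\rho=\sum_Pw_P\,|P\rangle\langle P|\otimes|P'\rangle\langle P'|,\qquad w_P>0.$$
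Here $P$ runs over an orthonormal basis $\varphi,a,b,\varphi'$ of the first slot, and $P'$ runs over an orthonormal basis of the second.

The range projection of $\Gamma_2(\rho)$ is the available signature
$$\mathcal E=\sum_PP\otimes P^*\otimes P\otimes P^*.$$
The one-leg marginals of $a$ and $b$ are $(I\pm\eta Z)/2$ for some real $\eta$. Tracing out the two outer strands of $\mathcal E$ gives $I+\frac12\eta^2Z\otimes\bar Z$. Lemma 8.1 forces $\eta=0$. So $a$ and $b$ are proportional to unitaries, and after rotating $X,Y$ the basis is the frame $I,X,Y,Z$.

Now regard a pair of parallel edges as a single edge with a label $P\in\{I,X,Y,Z\}\cong\mathbb F_2^2$. Joining two slots pairs their labels by $\operatorname{Tr}(PQ)/2$, which is equality of labels. We have three signatures on labels:

- $\mathcal E$, which is equality of arity four;
- $H_2$, which gives the weight $2^{|P|}$, where $|I|=0$, $|X|=|Y|=1$ and $|Z|=2$;
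- three bare wires, which give the ternary signature $\operatorname{Tr}(PQR)$.

Join the ternary signature to its adjoint along $R$, through $H_2$. Use $\mathcal E$ to identify the two labels $P$, and again to identify the two labels $Q$. This gives the constraint $2^{|P+Q|}$ on doubled slots.

As in Lemma 2.7, we can now realize every planar spin system with edge weights $2^{|P+Q|}$ and optional vertex weights $2^{|P|}$. Both weights factor over the two bits of the label. So the value is the square of the value of the corresponding planar Boolean #CSP instance over $\left[\begin{smallmatrix}1&2\\2&1\end{smallmatrix}\right]$ and $[1,2]$. That value is positive, so we can recover it. It is #P-hard to compute by Theorem 2.6, contrary to our assumption. ∎

## 9 Proof of the Main Theorem

**Proof of tractability.** Condition 1 is handled by Theorem 4.8, and condition 2 by Lemma 4.2. Under condition 3, an instance splits into paths and cycles, which are evaluated by matrix multiplication. Under condition 4 we use Kasteleyn's algorithm, either directly or through Lemma 2.5. The edge is a matchgate in every real basis and in the circular basis.

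**Proof of hardness.** Suppose that $\operatorname{Pl-Holant}(\mathcal F)$ is not #P-hard and that condition 1 fails.

If some available binary is not flat, Theorem 5.1 gives condition 2, 3 or 4. Otherwise the assumptions of Section 6 hold. If an Ising box is available, Theorem 7.1 gives condition 4. If none is available, Theorem 8.2 gives condition 4.

So whenever all four conditions fail, the problem is #P-hard. ∎
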